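# Positive presentations of dimension modules: Williams' conjecture up to finite ambiguity, and the Generalized Spectral Conjecture

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $R$ be a unital subring of $\mathbb R$. Wehrung [We] studies finitely presented ordered modules over ordered rings. His Problem 3 asks for an analogue over $R$ of the Grillet–Effros–Handelman–Shen theorem, that is, a description of the ordered modules that are limits of nonnegative matrices.

We study the stationary version of this question. A nonnegative square matrix $A$ presents its *dimension module* $\operatorname{coker}(I-tA)$, ordered by the image of $R_+[t]^n$. This is a finitely presented ordered $R[t]$-module in Wehrung's sense. The existence and the uniqueness of such positive presentations are long-standing problems.

Square matrices $A,B$ are *strong shift equivalent* (SSE) over a semiring if they are joined by a chain of steps $XY\rightsquigarrow YX$ over that semiring. They are *shift equivalent* if $AX=XB$, $YA=BY$, $XY=A^k$ and $YX=B^k$ for some $X,Y,k$. Over $\mathbb Z$ and over fields the two relations coincide [BH2].

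Williams [Wi] proved that SSE over $\mathbb Z_+$ is topological conjugacy of the associated shifts of finite type. Williams' conjecture asserted that shift equivalence implies conjugacy. Recall that a nonnegative matrix is *primitive* if some power is strictly positive.

**Theorem A.** *Let $A\ne(1)$ be a primitive integer matrix. Let $\mathcal M$ be the finite set of $m\ge1$ for which its shift has no orbit of least period $m$. The primitive integer matrices shift equivalent to $A$ over $\mathbb Z$ fall into at most $\prod_{m\in\mathcal M}m$ conjugacy classes. In particular, if every least period $m\ge2$ occurs, then all of them define conjugate shifts.*

**Corollary.**

1. *(Little Shift Equivalence Conjecture [Bo, §3].) A nonnegative integer matrix with nonzero spectrum $(k)$ is SSE over $\mathbb Z_+$ to $(k)$.*
2. *Williams' conjecture holds for two primitive matrices if one of them is strictly positive or is $2\times2$.*
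3. *For each fixed mixing shift of finite type, conjugacy to it is decidable.*

*Proof.* For (1), deleting sources and sinks leaves a primitive matrix. Repeated rank factorization makes it SSE over $\mathbb Z$ to $(k)$, and Theorem A applies if $k>1$. In (2), all periods occur unless the matrix is $(1)$. For (3), decide shift equivalence [KR1], then search in parallel for an SSE to each of finitely many fixed representatives. ∎

**Theorem B.** *Let $R$ be a subfield of $\mathbb R$, and let $A,B$ be primitive and shift equivalent over $R$. If $R=\mathbb Q$ or $\operatorname{tr}A>0$, then $A$ and $B$ are SSE over $R_+$.*

This contains the Positive Rational Shift Equivalence Conjecture [Bo, Conjecture 5.1] and its real analogue [BKR].

**Theorem C** (Generalized Spectral Conjecture of Boyle and Handelman, strong form). *Let $A$ be a square matrix over any unital subring $R\subseteq\mathbb R$. Suppose that $A$ has a simple eigenvalue $\lambda>0$ exceeding the moduli of all the others. Suppose also:*

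- *if $R=\mathbb Z$, the integers $o_m$ defined by $\det(I-tA)=\prod_m(1-t^m)^{o_m}$ are nonnegative;*
- *if $R\neq\mathbb Z$, then for all $m,k\ge1$ we have $\operatorname{tr}A^m\ge0$, and $\operatorname{tr}A^m>0$ implies $\operatorname{tr}A^{mk}>0$.*

*Then $A$ is SSE over $R$ to a primitive matrix.*

These conditions are necessary [BH1]. For a nonnegative integer matrix, $o_m$ counts the orbits of least period $m$.

### Previous results

Kim and Roush [KR2], and then Wagoner [Wa], disproved Williams' conjecture for primitive matrices. Their examples have $\operatorname{tr}A=\operatorname{tr}A^2=0$, so some hypothesis on periods is needed. Positive results covered $2\times2$ matrices under restrictions on the determinant (Cuntz–Krieger, Baker, Choe; see [J]). In 2026 Jeandel [J] settled Ashley's example and finitely many of Baker's examples by computer. He lists (1), and the $2\times2$ case of (2), as open.

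Theorem B was known for positive matrices that have a single nonzero eigenvalue, or that are joined by a path of positive shift equivalent matrices [BKR].

Realization of the nonzero spectrum alone was known when $\lambda\in R$ and for positive trace over dense rings [BH1], and over $\mathbb Z$ and $\mathbb Q$ [KOR]. Special cases of Theorem C are in [BH2], and its weak and strong forms were shown equivalent in [BS2]. It was open even over $\mathbb Z$ and $\mathbb R$.

We do not obtain a conjugacy algorithm uniform in both matrices, and we prove uniqueness only over $\mathbb Z$ and fields. A sentence in [BKR, §2] mentions positive matrices that are SSE over a dense ring but not over its positive cone; I have not examined that example. Over $\mathbb Z[1/p]$, such an example would scale to a strictly positive counterexample to Williams' conjecture, contrary to (2). The later accounts [BS2, J] record no such counterexample.

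### Method and tools

We solve both problems over a ring of convergent power series, and then return to polynomials by truncation. A fixed family of loops of nearly full entropy absorbs the truncation errors.

Several ideas are borrowed: positive row and column operations [BW], factoring and truncating power series [KOR], splitting off loops [BBG], convergent arithmetic power series [Ha], and the relevance of $K_2$ of truncated polynomial rings [Wa].

Write $\mathrm{St}_n(S)$ for the Steinberg group of a commutative ring $S$, with generators $x_{ij}(a)$. It maps onto the elementary group $E_n(S)$ with kernel $K_2(n,S)$. Call two polynomial matrices *equivalent* if, after adjoining identity blocks, they differ by left and right multiplication by elements of $E_n(R[t])$. We use four published theorems.

- **[BS1]** $A$ and $B$ are SSE over $R$ if and only if $I-tA$ and $I-tB$ are equivalent.
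- **[vdK]** $K_2(n,S)$ is central in $\mathrm{St}_n(S)$ for $n\ge4$.
- **[M]** Let a group $\Gamma$ act by homeomorphisms on a path-connected, simply connected space covered by the translates of a path-connected open set $W$. Then $\Gamma$ is presented by the generators $\{g:gW\cap W\neq\emptyset\}$ and the relations $g\cdot g'=gg'$ that hold among them.
- **[SD, KMS]** The generators and relations for relative $K_2$ stated in §10.

## 2. Positive moves

Inequalities between series or matrices are coefficientwise. A square matrix $T$ over $R[[t]]$ is *admissible* if $T\ge0$ and $T(0)$ is nilpotent. We view it as a weighted directed graph.

A *move* adds to one row a linear combination of the other rows, or does the same with columns. Moves are always applied to $I-T$. A move is *forward* if its coefficients are nonnegative.

A *basic* row move adds $x$ times row $j$ to row $i$, where $x$ is a monomial with $0\le x\le T_{ij}$. It replaces an edge by its continuations, so it preserves admissibility. Basic column moves are defined symmetrically.

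**Lemma 2.1.** *A move with polynomial coefficients between admissible matrices is a forward move followed by the inverse of a forward move, through an admissible matrix. Both forward moves are products of basic moves.*

*Proof.* Adding $\sum_jx_j\,\mathrm{row}_j$ to row $i$, where $x_i=0$, preserves nonnegativity exactly when $x\le T_i+xT$. This condition holds for $x=0$ and is closed under coefficientwise maximum. So it holds for $\max(x,0)$, and it remains to treat $x\ge0$.

Order the indices so that $T(0)$ is strictly upper triangular. Among the terms of $x$ of least degree, take the one with least index $j$. It is at most $T_{ij}$. Perform that basic move and repeat. ∎

Applied to constant terms, this argument shows that any forward move preserving nonnegativity also preserves admissibility. The next lemma is essentially in [BW].

**Lemma 2.2.** *Each admissible polynomial matrix $T$ determines an SSE class $[T]$ over $R_+$, and $[tA]$ is the class of $A$. The class is unchanged by deleting a source or a sink, and by polynomial moves between admissible matrices.*

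*Proof.* For linear $T=T_0+tT_1$, take the class of $(I-T_0)^{-1}T_1$, which is also that of $T_1(I-T_0)^{-1}$. It is unchanged by constant moves and by deleting sources and sinks.

For general $T$, form a linear matrix $T^\sharp$ on vertices $(i,l)$, $0\le l\le k_i$, where $k_i$ is at least the degree of row $i$. It has edges $(i,l)\to(i,l+1)$ of weight $t$, and edges $(i,l)\to(j,0)$ weighted by the coefficient of $t^l$ in $T_{ij}$. Put $[T]=[T^\sharp]$. This is independent of the $k_i$ and ignores sources and sinks. For linear $T$ it agrees with the first definition, by constant column moves.

Consider a basic row move with $x=at^m$, and take $k_i\ge k_j+m$. Suppose there is an edge $(i,m+l)\to(j,l)$ of weight $a$, as there is initially for $l=0$. A constant row move replaces it by the required edges to level $0$ and, if $l<k_j$, an edge of weight $at$ to $(j,l+1)$. A constant column move replaces the latter by an edge $(i,m+l+1)\to(j,l+1)$ of weight $a$. Iterating proves invariance under basic row moves, and hence under all row moves.

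The transposed construction gives a class invariant under column moves. Forward row moves and deletion of sources turn the transposed linearization into $T$. So the two classes agree. ∎

## 3. Convergent series over $R$

Fix $\rho>0$, with $\rho<1$ if $R=\mathbb Z$. Every other unital subring of $\mathbb R$ is dense. Put
$$\mathcal B=\Big\{f\in\mathbb R[[t]]:\|f\|=\sum|f_m|\rho^m<\infty\Big\},\qquad \mathcal A=\mathcal B\cap R[[t]].$$
Matrices over the Banach algebra $\mathcal B$ carry the operator norm.

We write $f_k\to0$ if **both** $\|f_k\|\to0$ **and** the order of vanishing of $f_k$ at $0$ tends to infinity. Limits, neighborhoods and closeness refer to this ring topology unless the norm is mentioned. Every element is the limit of its truncations.

Fix $y=at$ with $0<a\in R$ and $a\rho<1$, taking $y=t$ if $R=\mathbb Z$. Then $y^k\to0$. We use two elementary facts.

- For $0<x\le\rho$, evaluation at $x$ maps $t\mathcal A_+$ onto $\mathbb R_+$. To see this, expand greedily in powers of $y(x)$.
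- Suppose the zeros of $f\in1+tR[t]$ in $|t|\le\rho$ are real, simple and interior. Then $f$ divides, in $\mathcal B$ or in $\mathcal A$, every element of that ring vanishing at these zeros. The quotient depends norm-continuously on the element.

Let $G_L=\{g\in SL_n(\mathcal B):g\equiv I\bmod t^L\}$ and $\Gamma_L=G_L\cap SL_n(\mathcal A)$. In the norm topology, the homotopy $g(st)$, $0\le s\le1$, contracts $G_L$ and each of its balls about $I$.

**Lemma 3.1** (Rounding). *Given $\delta>0$, the following holds for all large $L$. For every $g\in G_L$ there is $k\in G_L$ with $\|k^{\pm1}-I\|<\delta$ and $kg\in\Gamma_L$. The same holds with $gk$ in place of $kg$.*

*Proof.* Take $k=\exp\sum_{m\ge L}Y_mt^m$ with traceless $Y_m$, chosen successively. The coefficient of $t^m$ in $kg$ is $Y_m+Z_m$, where $Z_m$ is already determined. The earlier coefficients lie in $R$ and the determinant is $1$, so $\operatorname{tr}Z_m\in R$.

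We can therefore choose a traceless $Y_m$ with $Y_m+Z_m$ over $R$. Its entries can be taken arbitrarily small if $R$ is dense, and bounded by $n$ if $R=\mathbb Z$. In the latter case the exponent has norm $O(\rho^L)$. ∎

**Lemma 3.2.** *Let $F,F_0\in M_n(R[t])$, $n\ge2$, satisfy $F(0)=F_0(0)=I$ and $\det F=\det F_0=p$. Suppose the only zero of $p$ in $|t|\le\rho$ is a simple zero $\tau\in(0,\rho)$. Then $F_0$ is a limit of polynomial matrices equivalent to $F$.*

*Proof.* We first show that $\Gamma_1\subseteq E_n(\mathcal A)$. Gaussian elimination modulo $t^L$ reduces this to the same statement for $\Gamma_L$. By rounding closely spaced points of a path in $G_L$, we see that for large $L$ the group $\Gamma_L$ is generated by elements near $I$ in norm. These lie in $E_n(\mathcal A)$, again by Gaussian elimination.

The kernels of $F(\tau)$ and $F_0(\tau)$ are lines. Lifting real elementary matrices, choose $V\in\Gamma_1$ so that $(FV)(\tau)$ and $F_0(\tau)$ have the same kernel. Then $U=F_0\operatorname{adj}(FV)/p$ lies in $\Gamma_1$, and $F_0=UFV$. Now truncate the elementary factors of $U$ and $V$. ∎

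**Lemma 3.3.** *Let $R$ be $\mathbb Z$ or a field, and let $n\ge3$.*

*(a) If $g_k\to I$ in $SL_n(\mathcal A)$, then for large $k$ the matrix $g_k$ is a product of elementary matrices tending to $I$. Their number is bounded in terms of $n$.*

*(b) Let $\Lambda$ be the ring of sequences in $R[t]$ that converge in $\mathcal A$, or the ring of all convergent sequences in $\mathcal A$. Let $J$ be its ideal of null sequences. The kernel of the limit map $\mathrm{St}_n(\Lambda)\to\mathrm{St}_n(\mathcal A)$ is generated, as a group, by the $x_{ij}(z)$ with $z\in J$.*

*Proof.* Every null sequence is a product of two null sequences: write $z_k=y^{e_k}(z_k/y^{e_k})$ with $e_k\to\infty$ slowly.

For (a), Gaussian elimination reduces us to blocks $\operatorname{diag}(u^{-1},u)$ with $u\to1$. Write $u=1-ab$ with $a,b\to0$. Then
$$\operatorname{diag}(u^{-1},u)=e_{21}(b)\,e_{12}(-a)\,e_{21}(-b/u)\,e_{12}(ua).$$

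For (b), we have $\Lambda/J=\mathcal A$, so the kernel is the normal closure of the stated subgroup. We check normality by an argument going back to Tits and Vaserstein. The Steinberg relations handle conjugation of $x_{ij}(z)$ by every generator except $x_{ji}(a)$. For that case, first write $x_{ij}(z'z'')=[x_{im}(z'),x_{mj}(z'')]$ with $z',z''\in J$. ∎

## 4. A family of loops of nearly full entropy

Let $p=\det(I-tA)$ and $\tau=1/\lambda$, where $\lambda$ is the dominant eigenvalue. If $R=\mathbb Z$, assume $\lambda>1$. Choose $\rho_0>\tau$ so that $\tau$ is the only zero of $p$ in $|t|\le\rho_0$, with $\rho_0<1$ if $R=\mathbb Z$.

A *light monomial* is $\mu=at^i$ with $0<a\in R$, $i\ge1$ and $\mu(\rho_0)<1$. Every monomial in $tR_+[t]$ is a finite sum of light ones.

**Lemma 4.1.** *Let $P\in1+t\mathbb R[[t]]$, with $P/(1-t/\tau)$ holomorphic and zero-free near $|t|\le\rho_0$. Suppose $P_N=P/\prod(1-\mu)\equiv1\bmod t^N$, where the product is over finitely many light monomials of degree less than $N$. Then*
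$$-\log P_N=\sum_{m\ge N}(1+\varepsilon_m)\frac{(t/\tau)^m}{m},\qquad|\varepsilon_m|\le C\theta^m,$$
*where $\theta=(\tau/\rho_0)^{1/2}$ and $C$ depends only on $P$ and $\rho_0$.*

*Proof.* The coefficient of $t^m$ in $-\log P$ is $(\tau^{-m}+O(\rho_0^{-m}))/m$. Hence $i\sum_{\deg\mu=i}\mu(\tau)=O(1)$. For $m\ge N$, the monomials contribute to $\varepsilon_m$ an amount of absolute value
$$\sum_{i\mid m,\ i<N}i\sum_{\deg\mu=i}\mu(\tau)^{m/i}=O\Big(\sum_{i\le m/2}(\tau/\rho_0)^{m-i}\Big)=O(\theta^m).\qquad∎$$

For large $N$, choose $h=\sum_{N\le m<2N}h_mt^m\in R[t]$ with
$$\frac1{8N}\le h_m\tau^m\le\frac1{4N},\qquad\text{and put } q=1-h.$$
The positive root $\sigma$ of $q$ satisfies $\tau<\sigma\le8^{1/N}\tau<\rho_0$. It is simple, and it is the only root in $|t|\le\sigma$.

Write $1/q=\sum u_m(t/\sigma)^m$. Then $u_m$ tends to a positive limit, and
$$0\le u_m\le1,\qquad u_m\ge(8N)^{-2}\quad(m\ge N).\tag{1}$$
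Indeed, the numbers $h_m\sigma^m\ge1/(8N)$ sum to $1$. The terms $h$ and $h^2$ give the lower bound for $N\le m<3N$. Each later $u_m$ is an average of earlier ones with index at least $N$.

Once $N$ is fixed, choose $\rho\in(\sigma,\rho_0)$ so that $\sigma$ is the only zero of $q$ in $|t|\le\rho$. We use this $\rho$ in §3, and we topologize $q^{-1}\mathcal B$ through $f\mapsto qf$.

Call $f\in q^{-1}\mathcal B$ **ample** if $f\ge0$ and $(qf)(\sigma)>0$. For every $f\in q^{-1}\mathcal B$,
$$|f_m|\sigma^m\le\|qf\|,\qquad f_m\sigma^m\longrightarrow (qf)(\sigma)\lim u_m.\tag{2}$$
It follows that **ampleness is an open condition**.

## 5. Proof of Theorem C

If $R=\mathbb Z$ and $\lambda\le1$, the nonzero spectrum is $(1)$, and rank factorization reduces $A$ to $(1)$. Otherwise §4 applies. Padding with zeros, assume that $A$ has size $n\ge2$.

**Step 1. For every $N$ there is a product $q_N=\prod(1-\mu)$, over light monomials of degree less than $N$, with $q_N\equiv p\bmod t^N$.**

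For $R=\mathbb Z$ this is the hypothesis. Let $R$ be dense. The numbers $c_m=\tau^m\operatorname{tr}A^m$ tend to $1$, so the nonzero ones lie in an interval $[c,C]$ with $c>0$. Fix $0<\epsilon<\min(1/2,\ \tau/\rho_0,\ c/2C)$. We use only monomials with $\mu(\tau)\le\epsilon^{\deg\mu}$.

After removing factors of degree less than $m$, the quotient is $1-at^m+\cdots$ with $a\in R$. Taking logarithms gives
$$ma\tau^m=c_m-\sum_{i\mid m,\ i<m}i\sum_{\deg\mu=i}\mu(\tau)^{m/i}.$$
Inductively $i\sum_{\deg\mu=i}\mu(\tau)\le c_i$. So the subtracted sum is at most $\sum_{i\mid m,\,i<m}c_i\epsilon^{m-i}<c$, and by hypothesis it vanishes if $c_m=0$. Thus $a\ge0$. By density, $at^m$ is a sum of permitted monomials, and the induction continues.

**Step 2. For large $N$ we have $p=Q(1-s)$, where $Q=qq_N$ and $s$ is ample.**

Put $x=t/\tau$ and
$$\Phi=\exp\Big(-\sum_{m\ge N}\frac{x^m}m\Big)=(1-x)\exp\sum_{m<N}\frac{x^m}m.$$
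Since $d\Phi/dx=-x^{N-1}\exp\sum_{m<N}x^m/m$, we have $1-\Phi\ge0$. For $N\le m<2N$, the coefficient of $x^m$ in $1-\Phi$ is $1/m$. Therefore $1-\Phi\ge2h$.

Let $\|\cdot\|_\sigma$ be the norm with $\sigma$ in place of $\rho$. From $(\sigma/\tau)^N\le8$ we get $\|\Phi\|_\sigma=O(N^8)$. Lemma 4.1 gives $p/q_N=\Phi+e$, where $t^N\mid e$ and $\|e\|_\sigma=O(N^8\theta^N)$. Hence
$$s=\frac{1-h-\Phi-e}{q}\ \ge\ \Big(\frac1q-1\Big)-\frac eq.$$
Now $s_m=0$ for $m<N$. For $m\ge N$, (1) gives $s_m\sigma^m\ge(8N)^{-2}-O(N^8\theta^N)$, which is positive for large $N$. Fix such an $N$.

**Step 3. A matrix factorization.**

Let $\mathbf 1$ be the all-ones column, and let $E=\mathbf 1e_1^T$, which is idempotent. Put $C_1=hE$, and let $C_2,\dots,C_k$ be the matrices $\mu E$ for the monomials of Step 1. Then $\Pi=\prod(I-C_j)=I-(1-Q)E$.

For large $l$, all entries of
$$S_0=\mathbf 1\,\big(s-(n-1)y^l/Q,\ y^l/Q,\ \dots,\ y^l/Q\big)$$
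are ample. The matrix
$$\Pi(I-S_0)=I-\mathbf 1\,\big(1-p-(n-1)y^l,\ y^l,\ \dots,\ y^l\big)$$
is polynomial and has determinant $p$. By Lemma 3.2 and openness, $I-tA$ is equivalent to a polynomial matrix $F=\Pi(I-S)$, where $S(0)=0$ and all entries of $S$ are ample.

**Step 4. Truncation.**

Put $H_0=F$ and $H_j=(I-C_j)^{-1}H_{j-1}$. Then $H_j=F+(Q_j^{-1}-1)EF$, where $Q_j$ is the product of the first $j$ scalar factors of $Q$, starting with $q$.

Since $H_k=I-S$, all entries of $EF(\sigma)$ are negative. By (2), every entry of every $H_j$ with $j\ge1$ has eventually negative coefficients.

Let $F_j$ be the truncation of $H_j$ at a large degree $M$. The matrix $X_j=(I-C_j)F_j-F_{j-1}$ vanishes through degree $M$, and above that degree it agrees with $-C_jF_j$. So $X_j\ge0$, and $X_j$ has no zero entry. Also $I-F_k\ge0$. Thus
$$I-B=\begin{pmatrix}I-C_1&&&-X_1\\-I&\ddots&&\vdots\\&\ddots&I-C_k&-X_k\\&&-I&F_k\end{pmatrix}$$
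defines an admissible polynomial matrix $B$ with strongly connected graph.

Add to the last block column the $j$th block column times $F_j$, for each $j\le k$. That column becomes $(F,0,\dots,0)^T$. Eliminating with the subdiagonal blocks shows that $I-B$ is equivalent to $F$.

Write $B^\sharp=B_0+tB_1$, with the $k_i$ of Lemma 2.2 minimal, so that its graph is strongly connected. Then $I-B$ is equivalent to $I-t(I-B_0)^{-1}B_1$. Delete from $(I-B_0)^{-1}B_1$ the indices of the zero columns of $B_1$. The remaining nonnegative matrix $A'$ is irreducible, as one sees by cutting paths after each edge of weight $t$.

By [BS1], $A'$ is SSE to $A$ over $R$. It has a single eigenvalue of maximal modulus, so it is primitive. ∎

## 6. From series back to conjugacies

From now on $R$ is $\mathbb Z$ or a field. Matrices have size $n\ge5$ and are indexed by $0,\dots,n-1$.

A *word* over a ring $S$ is an element $(U,V)$ of $\mathrm{St}_n(S)^2$. It acts on matrices by $K\mapsto UKV^{-1}$. Each move has an evident word, and hence so does each sequence of moves.

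Let $\mathcal O$ be the set of matrices $K$ over $q^{-1}\mathcal A$ such that $\det K=p/q$ and $pK^{-1}$ has entries in $\mathcal A$. It is invariant under words over $\mathcal A$.

Call $K=I-T\in\mathcal O$ **good** if $T$ is admissible and all its entries are ample. This condition is open in $\mathcal O$. A *good path* is a finite sequence of moves over $\mathcal A$ through good matrices.

A *system* is a triple $\Sigma=(K,c,b)$ with the following properties: $K=I-T\in\mathcal O$, the matrix $qK$ is polynomial, $c$ is a column and $b$ a row over $R[t]/(q)$, and $qT\equiv cb\bmod q$. Polynomial words act on systems by
$$(U,V)\Sigma=(UKV^{-1},\,Uc,\,bV^{-1}).$$
Any polynomial lifts of $b$ and $c$ give a polynomial matrix
$$B=\begin{pmatrix}h&b\\c&D\end{pmatrix},\qquad D=T-cb/q,$$
which we call a *representative* of $\Sigma$.

A system is *positive* if $T$ is admissible and each entry of $b$ and $c$ is either zero or positive at $\sigma$. It is *good* if moreover $K$ is good.

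**Lemma 6.1.** *A positive system has admissible representatives, and they all have the same class, written $[\Sigma]$. A polynomial move between positive systems preserves this class.*

*Proof.* Start with any representative. By (2), $b/q$ and $c/q$ have eventually nonnegative coefficients. Let $x$ and $z$ be their truncations at a large degree $M$. The lifts $b'=b-qx$ and $c'=c-qz$ give a representative $B_M$, with
$$D'=T-c'b'/q=D+cx+zb-qzx.$$
The vectors $b',c'$ vanish through degree $M$, and above that degree they agree with $hx$ and $hz$. The matrix $D'$ agrees with $T$ through degree $2M+1$, and above that degree it agrees with $hzx$. These high-degree terms involve only coefficients of $x,z$ of degree greater than $M-\deg h$. So $B_M$ is admissible.

For large $M$, the matrix $B_M$ does not depend on the initial lifts, since $b'/q$ and $c'/q$ are the tails of $b/q$ and $c/q$. If the initial representative is admissible, forward moves through admissible matrices turn it into $B_M$. Lemma 2.2 shows that $[\Sigma]$ is well defined.

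For the last assertion, Lemma 2.1 lets us assume that the move is forward. Apply it to $I-B_M$, with $M$ greater than the degree of its coefficients. In the new representative, the lower right block agrees with the new $T$ through degree $M$, and no subtraction occurs elsewhere. So the new representative is admissible, and Lemma 2.2 applies. ∎

**Proposition 6.2.** *Let $\Sigma,\Sigma'$ be good systems, and let $\beta$ be a polynomial word with $\beta\Sigma=\Sigma'$. Suppose the image of $\beta$ in $\mathrm{St}_n(\mathcal A)^2$ is the word of a good path from $K$ to $K'$. Then $[\Sigma]=[\Sigma']$.*

*Proof.* A polynomial good path starting at a good system passes through good systems. Indeed, a move changes only one entry of $(c,b)$, and $c(\sigma)b(\sigma)=(qT)(\sigma)$ stays strictly positive. By Lemma 6.1, such a path preserves the class.

Truncate the coefficients of the given path at degree $k$. For large $k$ this gives a polynomial good path; call its word $\beta_k$. Then $[\beta_k\Sigma]=[\Sigma]$.

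By Lemma 3.3(b), $\beta_k\beta^{-1}$ is a product of a fixed number of generators whose parameters tend to $0$. For large $k$ these form a polynomial good path from $\Sigma'$ to $\beta_k\Sigma$. ∎

It remains to construct good paths with prescribed words.

## 7. Words of high order

Let $K=I-T$ be good. The spectral radius of $T(x)$ is continuous and vanishes at $x=0$. On $[0,\tau]$ it can equal $1$ only at a zero of $p$. It follows that $1$ is the Perron root of the positive matrix $T(\tau)$. So the left kernel of $K(\tau)$ is spanned by a positive row $\ell_K$.

The determinant of $pK^{-1}$ has a simple zero at $\sigma$, and $(pK^{-1})(qK)=pqI$. So the image of $(qK)(\sigma)$ is the line $\ker(pK^{-1})(\sigma)$. It is spanned by a positive column $\alpha_K$.

If $(U,V)$ carries $K$ to a good $K'$, then $\ell_{K'}U(\tau)$ is a multiple of $\ell_K$, and $U(\sigma)\alpha_K$ is a multiple of $\alpha_{K'}$. Call the word *oriented* if both multiples are positive. Words of good paths are oriented, because a move leaves some coordinate of each vector unchanged.

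Write $R_L=R[t]/(t^L)=\mathcal A/t^L\mathcal A$.

**Proposition 7.1.** *For each good $K$ there is an $L$ with the following property. Every oriented word over $\mathcal A$ that fixes $K$ and is trivial in $\mathrm{St}_n(R_L)^2$ is the word of a good loop at $K$.*

*Proof.* Choose a neighborhood $\mathcal U\subseteq G_1$ of $I$ in $SL_n(\mathcal B)$ such that $I-UKV^{-1}$ has ample entries for all $U,V\in\mathcal U\mathcal U$.

Call a product of generators of $\mathrm{St}_n(\mathcal A)$ *short* if its partial products, read from the right, lie in $\mathcal U$. By Lemma 3.3(a), every element of $SL_n(\mathcal A)$ close to $I$ has a short expression.

Let $\mathcal Z\subseteq K_2(n,\mathcal A)$ be the subgroup of elements having an expression whose partial products lie in $\mathcal U\mathcal U$. It is central, and $\mathcal Z\times\mathcal Z$ consists of words of good loops.

*Step 1. For some $l$, every element of $K_2(n,\mathcal A)$ that is trivial in $\mathrm{St}_n(R_{2l})$ lies in $\mathcal Z$.*

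Assign to a matrix with a short expression the class of that expression in $\mathrm{St}_n(\mathcal A)/\mathcal Z$. This is well defined. It is multiplicative whenever $g$, $g'$ and $gg'$ all have short expressions.

Let $W$ be the open norm ball of radius $\delta$ about $I$ in $G_l$. For $\delta$ small and $l$ large, every element of $\Gamma_l\cap WW^{-1}$ has a short expression, and $\Gamma_lW=G_l$ by Lemma 3.1. Since $G_l$ is contractible, Macbeath's theorem [M] extends our assignment to a homomorphism
$$\varphi:\Gamma_l\to\mathrm{St}_n(\mathcal A)/\mathcal Z$$
lifting the inclusion of $\Gamma_l$ in $SL_n(\mathcal A)$.

Any conjugate of $x_{ij}(t^{2l}a)=[x_{im}(t^l),x_{mj}(t^la)]$ is a commutator of two elements lying over $\Gamma_l$. Since $K_2(n,\mathcal A)$ is central, the class of this commutator lies in $\varphi(\Gamma_l)$. These conjugates generate the kernel of reduction modulo $t^{2l}$. Finally, an element of $\varphi(\Gamma_l)$ lying over $I$ is trivial. This proves Step 1.

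*Step 2. For every $L$, the oriented stabilizer of $K$ in $G_L^2$ is path-connected in norm.*

Let $G_L$ act on pairs of rays by $U(\ell,\alpha)=(\ell U(\tau)^{-1},U(\sigma)\alpha)$. Evaluation $G_L\to SL_n(\mathbb R)^2$ at $\tau,\sigma$ has a local section, obtained by interpolating logarithms with polynomials in $t^L\mathbb R[t]$.

Hence the orbit map $G_L\to S^{n-1}\times S^{n-1}$ at $(\ell_K,\alpha_K)$ is a fiber bundle. Its base is simply connected and its total space is path-connected. So the stabilizer of this pair of rays is path-connected.

For $U$ in that stabilizer, $(pK^{-1})U(qK)$ vanishes at $\tau$ and at $\sigma$. Therefore $V=K^{-1}UK$ lies in $G_L$ and depends continuously on $U$. This proves Step 2.

*Step 3.* Choose $\delta'<1/4$ small, and then $L\ge2l$ large, so that:

- Lemma 3.1 holds for $\delta'$;
- elements of $G_L$ within $\delta'$ of $I$ lie in $\mathcal U$;
- elements of $\Gamma_L$ within $4\delta'$ of $I$ have short expressions with all parameters in $t^{2l}\mathcal A$.

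Let $\gamma$ be a word as in the statement. By Step 2, there are points $1=g_0,g_1,\dots,g_r$ in the stabilizer of $K$ in $G_L^2$, ending at the image of $\gamma$, with each $g_{i+1}g_i^{-1}$ within $\delta'$ of $1$. Round them to $k_ig_i\in\Gamma_L^2$, with $k_0=k_r=1$.

Then $k_ig_iK=k_iK$, and successive quotients of the $k_ig_i$ are within $4\delta'$ of $1$. Their short expressions therefore form a good loop. Its word $\gamma'$ is trivial modulo $t^{2l}$ and has the same matrices as $\gamma$. By Step 1, $\gamma'^{-1}\gamma\in\mathcal Z\times\mathcal Z$. ∎

## 8. Constructing good paths

Call $K=I-T\in\mathcal O$ **half-good** if
$$T=\begin{pmatrix}s&v\\w&D\end{pmatrix}$$
is admissible, its row $(s,v)$ of index $0$ has ample entries, $w$ and $D$ have entries in $\mathcal A$, and $D(\rho)$ has spectral radius less than $1$. A *half-good path* passes through half-good matrices by forward moves over $\mathcal A$ and their inverses.

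For half-good $K$, put $z=(I-D)^{-1}\mathbf 1$. Let $g(x,x')$ be the word that adds $x$ times row $0$ to every other row and subtracts $x'\sum_{j\ge1}z_j\,\mathrm{col}_j$ from column $0$. It is additive in $(x,x')$. Put $g^K_k=g(y^k,y^k)$.

**Lemma 8.1.** *Let $\gamma$ be the word of a half-good path from $K$ to $K_1$. For large $k$, there is a good path from $g_k^KK$ to $g_k^{K_1}K_1$ with word $g_k^{K_1}\gamma\,(g_k^K)^{-1}$.*

*Proof.* Let $K'=I-T'\in\mathcal O$ be close to $K$, with $T'$ admissible and with blocks $s',v',w',D'$. The blocks of $I-g(x,x')K'$ are
$$s''=s'-x'v'z,\qquad v''=v',\qquad D''=D'+x\mathbf 1v',$$
$$w''=w'+(x'-x)\mathbf 1+\big[xs''\mathbf 1-x'(D'-D)z\big].$$
Let $(x,x')$ run through
$$(y^k,y^k),\quad(y^k,\,y^k+y^{k+1}),\quad(y^{k+1},\,y^k+y^{k+1}),\quad(y^{k+1},y^{k+1}).$$
In each case $x'\ge x$, and the bracket is $y^k$ times a vector close to $s\mathbf 1$ or to $ys\mathbf 1$. So these four matrices are good, for all $k\ge k_0$ and all such $K'$ in a fixed neighborhood of $K$. Changing $x'$ is one move, and $x$ can be changed one row at a time. We conclude:

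(∗) The matrices $g_k^KK'$, $k\ge k_0$, are joined by good paths with words $g^K_{k'}(g_k^K)^{-1}$. If $K'$ is itself good, then each $g_k^K$ with $k\ge k_0$ is the word of a good path from $K'$.

The second assertion holds for very large $k$ by openness, and then for all $k\ge k_0$ by the first.

It suffices to prove the lemma for a single forward move $\gamma$. By the formulas above, $I-g_k^KK$ exceeds $T$ by an ample series in every entry outside row $0$. A forward move between half-good matrices cannot add a nonzero multiple of row $0$ to another row, since that would create a pole. Hence $I-\gamma g_k^KK$ has ample entries outside row $0$. Row $0$ is ample for large $k$, because $\gamma g_k^KK\to K_1$. So $\gamma g_k^KK$ is good.

Fix a large $m$ and put $\eta=g_m^{K_1}\gamma$. By (∗) at $K_1$, for large $k$ there is a good path from $g_k^KK$ with word $\eta$. It ends at $(\eta g_k^K\eta^{-1})\,g_m^{K_1}K_1$.

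By Lemma 3.3(b), $\eta g_k^K\eta^{-1}$ is a product of a fixed number of generators whose parameters tend to $0$. We can therefore undo it along a good path. The total word is $g_m^{K_1}\gamma(g_k^K)^{-1}$, and (∗) lets us replace $m$ by $k$. ∎

A *list* is a tuple $(f_0;f_1,\dots,f_j)$ of series over $R$ without constant term such that $f_0$ is ample, $f_i\in\mathcal A_+$ and $f_i(\rho)<1$ for $i\ge1$, and $\prod(1-f_i)=p/q$. Zero members are ignored.

A *triangular matrix* of the list is a half-good $I-T$ such that $T$ has diagonal $f_0,\dots,f_j,0,\dots,0$ and has no off-diagonal entries outside row $0$.

To *split off* $a$ from a member $f$, where $a\in t\mathcal A_+$, $a\le f$ and $a(\rho)<1$, means to replace $f$ by $(f-a)/(1-a)$ and to append $a$. The result is again a list.

Each of the following four operations is carried out by a half-good path, provided $n$ leaves room for it.

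**(i) Reduction to triangular form.** For $j=1,\dots,n-1$ in turn, add $T_{jl}/(1-T_{jj})$ times column $j$ to each column $l\ne j$. The condition on the spectral radius persists, since a positive row $u$ with $u(I-D(\rho))>0$ retains this property. The resulting list is determined by the leading principal minors of $I-D$. In particular, $D$ and $D\oplus0$ give the same list.

**(ii) Changing $v$ in a triangular matrix.** An inverse forward row move adds any element of $\mathcal A_+$ to $v_j$. A forward column move changes $v_j+x$ into $v_j+xf_0$, for $x\in\mathcal A_+$. Together they raise $(qv_j)(\sigma)$ by any prescribed amount. Two ample series with the same value of $(qv_j)(\sigma)$ differ by an element of $\mathcal A$, so they are joined through their coefficientwise maximum. Thus $v$ can be changed arbitrarily, using only generators $x_{0j}$.

**(iii) Moving a member to an empty position.** Suppose a member other than $f_0$ equals $ab$, with $a,b\in\mathcal A_+$. Put $u=1-ab$, and call the two positions $1,2$. First arrange $v_1=(1+b)v_2$ by (ii), so that row $0$ stays ample. Then transform the corresponding block of $K$ by
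$$\begin{pmatrix}u&0\\0&1\end{pmatrix}\to\begin{pmatrix}u&-a\\0&1\end{pmatrix}\to\begin{pmatrix}1&-a\\-b&1\end{pmatrix}\to\begin{pmatrix}1&-a\\0&u\end{pmatrix}\to\begin{pmatrix}1&0\\0&u\end{pmatrix}.\tag{3}$$
The word of (3) has $U=x_{21}(b)x_{12}(-a)$ and $V^{-1}=x_{21}(-b)x_{12}(a)$. Taking $b=1$ shows that the members $f_i$, $i\ge1$, can be permuted freely.

**(iv) Splitting off $a$ from $f=f_i$.** Let $j$ be an empty position. If $i\ge1$, put $e=0$, arrange $v_i=(1+a)v_j$, and subtract row $j$ from row $i$. If $i=0$, put $e=y^k/q$ with $k$ large, and arrange $v_j=1+e$.

Now subtract $a$ times column $j$ from column $i$, and then add column $i$ to column $j$. With $r=f-a-ae$, the block of $T$ changes by
$$\begin{pmatrix}f&1+e\\0&0\end{pmatrix}\to\begin{pmatrix}r&1+e\\a&0\end{pmatrix}\to\begin{pmatrix}r&r+e\\a&a\end{pmatrix}.$$
Eliminate as in (i), using position $j$ first. By the determinant, the new diagonal entries are $(f-a)/(1-a)$ and $a$.

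**Lemma 8.2.** *Any two lists can be made equal, up to order, by finitely many splittings.*

*Proof.* Let the lists be $(f_i)$ and $(g_j)$. Suppose we have split off the same monomials of degree less than $m$ from both, leaving remainders $f_i^{(m)}$ and $g_j^{(m)}$ divisible by $t^m$.

Then $\prod(1-f_i^{(m)})=\prod(1-g_j^{(m)})$, so the terms of degree $m$ on the two sides have the same sum. Choose a common refinement of these two sums into light monomials, and split those off. This defines remainders for every $m$.

For $i\ge1$ we have $0\le f_i^{(m)}\le-\log(1-f_i^{(m)})\le-\log(1-f_i)\in\mathcal B$. Hence $f_i^{(m)}\to0$, and likewise $g_j^{(m)}\to0$ for $j\ge1$.

Fix a large $m$ and start again. By openness, we can split off all the $g_j^{(m)}$, $j\ge1$, from $f_0$, and all the $f_i^{(m)}$, $i\ge1$, from $g_0$. This changes nothing modulo $t^m$, so we can then split off the same monomials of degree less than $m$ as before.

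The two lists now have the same members of nonzero index. The product formula shows that their members of index $0$ agree too. ∎

## 9. Good systems for given matrices

**Lemma 9.1.** *Let $A_1,\dots,A_r$ be primitive and SSE over $R$, with $\lambda>1$ if $R=\mathbb Z$. One can choose $N,q,\rho$ so that for all large $n$ there are good systems $\Sigma_\nu=(K_\nu,c_\nu,b_\nu)$ of size $n$ with the following properties.*

*(a) $[\Sigma_\nu]$ is the SSE class of $A_\nu$ over $R_+$.*

*(b) For large $k$, a good path joins $K_\nu$ to $g_k^{K_\nu^0}K_\nu^0$, where $K_\nu^0$ is half-good. The list of $K_\nu^0$ does not depend on $n$, and its member $f_0$ has positive coefficients in all degrees at least $N$.*

*(c) There are oriented polynomial words $\beta_\nu$ with $\beta_\nu\Sigma_\nu=\Sigma_1$.*

*(d) Let $P$ be the group of polynomial words fixing $\Sigma_1$. For every $L$, the first projection $P\to\mathrm{St}_n(R_L)$ is onto.*

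*Proof.* Start from $tA_\nu$ and distinguish a vertex $0$. Any other vertex without a loop can be turned into a source by forward moves, and then deleted. We reach a strongly connected matrix
$$B=\begin{pmatrix}B_{00}&v\\w&D\end{pmatrix}$$
over $tR_+[t]$ in which every vertex other than $0$ has a loop.

Since $B(\tau)$ is irreducible with spectral radius $1$, the spectral radius of $D(\tau)$ is less than $1$. Choose $\rho_0$ so that the same holds for $D(\rho_0)$, for every $\nu$. The first-return series $f=B_{00}+v(I-D)^{-1}w$ satisfies $1-f=p/\det(I-D)$.

We use two operations. Both preserve $[B]$, strong connectivity, the presence of the loops, and the condition on $D(\rho_0)$.

- *Exposing.* Forward moves into row $0$ and column $0$ replace $v,w$ by $vD^k,D^kw$, leaving $D$ and $f$ unchanged. For large $k$, all entries of $v,w$ are nonzero, and $B_{00}$ contains any prescribed initial part of $f$.
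- *Splitting a light monomial $\mu\le B_{00}$.* Adjoin a sink $j$ with an edge $0\to j$ of weight $1$. Subtract $\mu$ times column $j$ from column $0$. Then add column $0$ to column $j$. This replaces $D$ by $\left(\begin{smallmatrix}D&w\\0&\mu\end{smallmatrix}\right)$ and $1-f$ by $(1-f)/(1-\mu)$.

Use them to remove all terms of $f$ of degree less than $N$. By Lemma 4.1, for large $N$ and every $\nu$ we then have $f_m>h_m$ for $N\le m<2N$. Fix $N,q,\rho$. At least one splitting has occurred, so $f$ has infinitely many terms.

Given a large $n$, expose so that $B_{00}-h\ge0$ has more than $n$ terms and $v,w$ have no zero entry. Bring the size up to $n$ by rerouting terms of $B_{00}-h$, each through a new vertex entered from $0$ by an edge of weight $1$. This uses the first two steps of the splitting operation, and it replaces $D$ by $D\oplus0$.

Write $F=I-B$, let $F_0$ be its row $0$, and put
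$$\Sigma(F)=\big(\operatorname{diag}(q^{-1},1,\dots,1)F,\ e_0,\ -F_0\big).$$
This is a positive system. Its matrix $K_\nu^0$ is half-good, and its list has $f_0=(f-h)/q$, whose coefficients are positive in all degrees at least $N$.

In the representative with $c=e_0$ and $b=(B_{00}-h,\,v)$, vertex $0$ has a single outgoing edge, of weight $1$. Eliminating that vertex gives back $B$. So $[\Sigma(F)]$ is the class of $A_\nu$.

Adding $w_i$ times row $0$ to row $i$, for each $i\ge1$, gives a good system $\Sigma_\nu$. This proves (a). For (b), apply the small move $g(0,y^k)$ to $K_\nu$, and then change the multipliers $w_i$ to $y^k$ one row at a time.

For (c), note that column operations on $F$, and row operations leaving row $0$ unchanged, induce polynomial words on $\Sigma(F)$. Undoing the last rerouting gives
$$\begin{pmatrix}F^-&-e_0\\0&1\end{pmatrix}.$$
Use the last column to clear the rest of row $0$. Add row $0$ to the last row, and exchange the first and last columns with a sign. The result is $1\oplus F^-$, up to reindexing $F^-$.

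Within its own size, $F^-$ differs by elementary operations from the direct sum of an identity matrix and a fixed matrix equivalent to $I-tA_1$. So for large $n$, polynomial words carry every $\Sigma_\nu$ to
$$\Sigma_*=(K_*,\ e_0,\ -e_0^T),\qquad K_*=q^{-1}\oplus(I-tA_1)\oplus I.$$
The resulting words $\beta_\nu$ have the correct sign at $\sigma$, since $\alpha_{K_\nu}$ is proportional to $c_\nu(\sigma)>0$.

To correct the sign at $\tau$, let $J$ be the diagonal sign matrix that is $-1$ on an even number of nonzero indices, including all those of $A_1$. A lift of $(J,J)$ fixes $\Sigma_*$ and negates the left kernel of $K_*(\tau)$. This proves (c).

For (d) we may work at $\Sigma_*$. Let $*$ be an index in its identity block. For $U=e_{*j}(qa)$ or $U=e_{j*}(pa)$, with $a\in R[t]$ and $j\ne*$, the matrix $V=K_*^{-1}UK_*$ is polynomial. It differs from $I$ only off the diagonal in row $*$ or column $*$, so it lies in $E_n(R[t])$. The pair $(U,V)$ fixes $K_*$, and it fixes $c$ and $b$ modulo $q$.

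Since $p$ and $q$ are units in $R_L$, the elements $x_{*j}(qa)$ and $x_{j*}(pa)$ generate $\mathrm{St}_n(R_L)$. ∎

## 10. Proof of Theorems A and B

### The finite obstruction

If $u=1-ab$ is a unit, the Dennis–Stein symbol is
$$\langle a,b\rangle=x_{21}(-b/u)\,x_{12}(-a)\,x_{21}(b)\,x_{12}(a/u)\,h_{12}(u)^{-1},$$
where $h_{12}(u)$ is the standard lift of $\operatorname{diag}(u,u^{-1})$. We use the sign convention of [Wb, III.5.11]. For $n\ge3$ these symbols satisfy
$$\langle a,b\rangle=\langle b,a\rangle^{-1},\qquad\langle a,b\rangle\langle a,c\rangle=\langle a,b+c-abc\rangle,\qquad\langle a,bc\rangle=\langle ab,c\rangle\langle ac,b\rangle.$$
In particular $\langle a,1\rangle=1$. The ideal $(t)\subset R_L$ is split and nilpotent, so the kernel of $K_2(n,R_L)\to K_2(n,R)$ is generated by the symbols with an argument in $(t)$ [SD, KMS].

For $m\ge1$, let $\mathcal F_m$ be generated by the $\langle a,b\rangle$ with $a\in(t^i)$, $b\in(t^j)$ and $i+j=m$. Then $K_2(n,R_L)=K_2(n,R)\times\mathcal F_1$, and $\mathcal F_{2L}=1$.

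The identity $\langle a,b+b'\rangle=\langle a,b\rangle\langle a,b'/(1-ab)\rangle$ shows that $\mathcal F_m/\mathcal F_{m+1}$ is generated by the symbols $\langle at^i,bt^j\rangle$ with $a,b\in R$ and $i+j=m$. It also shows that their classes are additive in $a$ and in $b$.

Suppose $R=\mathbb Z$ or $\mathbb Q$. Then these classes depend only on $ab$, $i$ and $j$. The third relation gives $\langle at^i,t^j\rangle=\langle at^{m-1},t\rangle^j$. In particular
$$\langle at^{m-1},t\rangle^m=\langle a,t^m\rangle\equiv\langle1,at^m\rangle=1.$$
Therefore
$$\mathcal F_m/\mathcal F_{m+1}\ \text{ is a quotient of }\ R/mR\qquad(R=\mathbb Z\text{ or }\mathbb Q).\tag{4}$$

### Counting classes

Take $A_1,\dots,A_r$ as in Lemma 9.1. Call $m$ *available* if some finite sequence of splittings of the list of $K_1^0$ produces a member whose coefficient of $t^m$ is positive. Every $m\ge N$ is available without splitting.

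We can therefore fix $n$ so large that there is room for all these splittings and two further members. We also leave room for the splittings of Lemma 8.2 that compare the $r$ lists. By §8, there is a good path from $K_\nu$ to $K_1$. Call its word $\gamma_\nu$.

Let $H$ be the group of oriented words over $\mathcal A$ fixing $K_1$. Let $H_0\le H$ consist of the words of good loops. Let $P^+$ be the oriented subgroup of $P$; it contains $[P,P]$. Take $L$ from Proposition 7.1, and let $\bar H$ be the stabilizer of $K_1\bmod t^L$ in $\mathrm{St}_n(R_L)^2$.

Modulo $t^L$, some word carries $K_1$ to an invertible diagonal matrix $\Delta$. Such a matrix acts on $\mathrm{St}_n(R_L)$ by ${}^\Delta x_{ij}(a)=x_{ij}(\Delta_ia\Delta_j^{-1})$. By centrality, the stabilizer of $\Delta$ is the direct product of $K_2(n,R_L)\times1$ and the perfect group $\{({}^\Delta V,V)\}$.

Hence there is a unique homomorphism
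$$\kappa:\bar H\to K_2(n,R_L)\quad\text{with}\quad\kappa(k,1)=k,$$
and its kernel is $[\bar H,\bar H]$. By uniqueness, we may compute it after conjugating to any diagonal form, where it is given by $\kappa(U,V)=U\cdot{}^\Delta V^{-1}$.

By Lemma 9.1(d), $\bar H$ is generated by the image of $P$ together with central elements. So the image of $P^+$ contains $\ker\kappa$. Also $\kappa(P^+)\supseteq K_2(n,R)$.

**Claim 1.** *The $A_\nu$ lie in at most $[K_2(n,R_L):\kappa(P^+)\kappa(H_0)]$ SSE classes over $R_+$.*

Put $\delta_\nu=\beta_\nu\gamma_\nu^{-1}\in H$. Suppose $\kappa(\delta_\mu)$ and $\kappa(\delta_\nu)$ lie in the same coset. Then there are $\pi\in P^+$ and $\eta\in H_0$ with $\kappa(\delta_\mu^{-1}\pi\delta_\nu)=\kappa(\eta)$.

The image of $P^+$ contains the normal subgroup $\ker\kappa$. So we can alter $\pi$ to make $\delta_\mu^{-1}\pi\delta_\nu$ and $\eta$ equal in $\bar H$. By Proposition 7.1, $\delta_\mu^{-1}\pi\delta_\nu\in H_0$. Thus
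$$\beta_\mu^{-1}\pi\beta_\nu=\gamma_\mu^{-1}\,(\delta_\mu^{-1}\pi\delta_\nu)\,\gamma_\nu.$$
The left side is a polynomial word carrying $\Sigma_\nu$ to $\Sigma_\mu$. The right side is the word of a good path. Proposition 6.2 gives $[\Sigma_\nu]=[\Sigma_\mu]$, which proves the claim.

**Claim 2.** *If $m$ is available, then $\mathcal F_m\subseteq\kappa(H_0)\mathcal F_{m+1}$.*

Let $a,b$ be positive monomials of total degree $m$. Take their coefficients to be $1$ if $R=\mathbb Z$, and sufficiently small if $R$ is a field. The corresponding symbols generate $\mathcal F_m/\mathcal F_{m+1}$.

By availability, we reach a triangular matrix with $ab$ in position $1$ and with position $2$ empty. Follow (3) for $(a,b)$, and return along (3) for $(ab,1)$, adjusting $v$ by (ii). By Lemma 8.1, a conjugate of the word of this loop lies in $H_0$.

To compute $\kappa$, clear $v$ modulo $t^L$ by row operations, obtaining a diagonal matrix $\Delta$. The word becomes the word of the two paths (3), which fixes $\Delta$, times a word in the generators $x_{0j}$. The second factor also fixes $\Delta$. Its $\kappa$ is trivial, because the subgroup generated by the $x_{0j}$ embeds in $E_n$.

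For the path (3), with $u=1-ab$, we have
$$U\cdot{}^\Delta V^{-1}=x_{21}(b)x_{12}(-a)x_{21}(-b/u)x_{12}(ua)=\langle a,-b/u\rangle h_{12}(u^{-1})=\langle a,b\rangle^{-1}h_{12}(u^{-1}).$$
So the loop has $\kappa=\langle a,b\rangle^{-1}\langle ab,1\rangle=\langle a,b\rangle^{-1}$. This proves the claim.

Together, the claims show that the $A_\nu$ lie in at most
$$\prod_{m\text{ not available}}|\mathcal F_m/\mathcal F_{m+1}|\tag{5}$$
SSE classes over $R_+$.

**Proof of Theorem A.** Suppose $m<N$ and $o_m>0$. Split off monomials $t^i$, $i<m$, in increasing degree, until the remainders of the original members are divisible by $t^m$. Since $p/q\equiv\prod(1-t^i)^{o_i}\bmod t^N$, their coefficients of $t^m$ sum to $o_m$. So $m$ is available.

Thus every unavailable $m$ lies in $\mathcal M$. By (4), the bound (5) is at most $\prod_{m\in\mathcal M}m$. This holds for every finite family of primitive matrices shift equivalent to $A$, which proves the theorem. ∎

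**Proof of Theorem B.** If $R=\mathbb Q$, then (5) equals $1$ by (4).

If $\operatorname{tr}A>0$, some member $f$ of the list has a positive coefficient of $t$. Choose a light monomial $a$ of degree $1$ with $2a\le f$. Splitting it off leaves $(f-a)/(1-a)\ge a/(1-a)$. So every $m$ is available, and again (5) equals $1$. ∎
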